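# SOS surfaces above a wall up to the roughening transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $(2+1)$D Solid-On-Solid model in an $L\times L$ box, with zero boundary conditions and a floor at height $0$, at an arbitrary inverse temperature $\beta$. For large $\beta$, Caputo et al. (2016) showed by cluster expansion that the surface rises to height $\frac1{4\beta}\log L+O(1)$, and that its level lines converge to nested curves built from a Wulff shape. We prove that this description, with the same constant $\frac1{4\beta}$, holds for every $\beta$ above the roughening point $\beta_{\rm R}$. It fails for every $\beta\le\beta_{\rm R}$, where the height is at least $(\frac1{2\beta}-o(1))\log L$. Thus the height produced by entropic repulsion jumps by a factor of at least two at the roughening transition. The proof replaces cluster expansion by a family of random-cluster representations, one for each integer or half-integer height.

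## 1. Introduction

Let $\Lambda_L=\{1,\dots,L\}^2$. The Solid-On-Solid (SOS) model on $\Lambda_L$ at inverse temperature $\beta>0$, with zero boundary conditions and a floor, is the law
$$\pi^0_{\Lambda_L}(\varphi)\propto\exp\Big(-\beta\sum_{x\sim y}|\varphi_x-\varphi_y|\Big)\tag{1.1}$$
on functions $\varphi:\mathbb Z^2\to\mathbb Z_{\ge0}$ that vanish off $\Lambda_L$. We write $\hat\pi^0_{\Lambda_L}$ for the model with no floor.

The model with no floor has a roughening transition. The variance of the height at the center is bounded in $L$ for large $\beta$ [BW] and diverges for small $\beta$ [FS]. It is bounded exactly when $\beta$ exceeds a critical value $\beta_{\rm R}$ [AHPS, Lam], and in that case the model has an infinite-volume limit $\mu$. (Our proofs use only this dichotomy, so "$\beta>\beta_{\rm R}$" may be read as "the variance is bounded".)

Bricmont, El Mellouki and Fröhlich [BEF] discovered that a floor lifts the surface to a height of order $\log L$. The resulting geometry is described by *level lines*. The $k$-level lines are the loops formed by the edges dual to pairs $x\sim y$ with $\varphi_x<k\le\varphi_y$. We call a loop *macroscopic* if its diameter is at least $\log^2L$. Caputo, Lubetzky, Martinelli, Sly and Toninelli proved the following.

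**Theorem** ([CLMST14, CLMST16], abridged). *For $\beta$ large enough, with high probability (w.h.p.) the top macroscopic level line has height $\frac1{4\beta}\log L+O(1)$. Along suitable non-critical sequences of $L$, the top level lines, rescaled by $L$, converge to the boundaries of unions of translates of dilated Wulff shapes.*

They also bounded the distance of the top line from the sides of the box, away from the corners, by $L^{1/3+o(1)}$. Caddeo, Kim and Lubetzky [CKL] proved a lower bound of order $L^{1/3}$, and Chen, Hegde, Kim and Serio [CHKS] proved the matching upper bound. Chen and Lubetzky [CL] treated the Discrete Gaussian model and narrowed the window of $L$ in which a new layer appears.

All of these works require $\beta$ to be large, as they treat level lines as polymers through cluster expansion. To our knowledge, even the constant $\frac1{4\beta}$ was unknown outside the perturbative regime. The numerical value $\beta_{\rm R}\approx0.806$ is smaller than the logarithm of the connective constant of $\mathbb Z^2$, so near $\beta_{\rm R}$ the Peierls sum itself should diverge. We determine the exact range of temperatures in which the picture above holds.

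Two quantities govern the answer. The first measures the frequency of tall spikes, and the second is the *step free energy* in the direction of a unit vector $v$:
$$c_\infty=\lim_{h\to\infty}e^{4\beta h}\mu(\varphi_0\ge h),\qquad \tau(v)=-\lim_{n\to\infty}\frac1{2n}\log\frac{\hat Z^{\xi_v}_{O_n}}{\hat Z^0_{O_n}}.\tag{1.2}$$
Here $O_n$ is the disc of radius $n$, $\xi_v$ is the indicator of a half-plane bounded by $\mathbb Rv$, and $\hat Z^\xi_{O_n}$ is the partition function with no floor and boundary condition $\xi$. Let $\mathcal W=\{z:z\cdot v\le\tau(v)\text{ for all unit }v\}$ be the Wulff shape, and set
$$\lambda_k(L)=c_\infty(1-e^{-4\beta})e^{-4\beta k}L,\qquad\lambda_c=2\tau(e_1)+\sqrt{|\mathcal W|}.\tag{1.3}$$
Heuristically, raising a region from height $k-1$ to $k$ gains $\lambda_k/L$ per site, by allowing deeper spikes, and costs $\tau$ per unit length of its boundary.

Let $Q=[0,1]^2$. For $\lambda\ge\lambda_c$, let $E_\lambda$ be the union of all translates of $\lambda^{-1}\mathcal W$ contained in $Q$. For $\lambda<\lambda_c$, let $E_\lambda=\emptyset$.

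**Theorem 1.1.** *Fix any $\beta>\beta_{\rm R}$. The limits in (1.2) exist, $0<c_\infty<\infty$, and $\tau$ extends to a norm. Let $L\to\infty$ and $k=k(L)$ be such that $\lambda_k(L)\to\lambda\in(0,\infty)$. The following hold under $\pi^0_{\Lambda_L}$.*

*(i) If $\lambda<\lambda_c$, then w.h.p. there is no macroscopic level line of height $k$ or more.*

*(ii) If $\lambda>\lambda_c$, then w.h.p. a macroscopic $k$-level line surrounds the center of the box. The union of all macroscopic $k$-level lines, rescaled by $L$, converges in probability to $\partial E_\lambda$ in Hausdorff distance.*

*(iii) If $\lambda>\lambda_c$, $\lambda':=e^{-4\beta}\lambda\ne\lambda_c$ and $x_L/L\to x\in\operatorname{int}(E_\lambda)\setminus E_{\lambda'}$, then $\varphi_{x_L+\cdot}-k$ converges in law to $\mu$.*

Put $\alpha_L=\frac1{4\beta}\log\big(c_\infty(1-e^{-4\beta})L/\lambda_c\big)$. By the theorem, the top macroscopic level line has height $\lfloor\alpha_L\rfloor$ w.h.p. whenever $\alpha_L$ stays away from the integers. In all cases its height is concentrated on two consecutive values.

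The main ingredient is the exact cost of the floor when the boundary is already within $O(1)$ of the typical height. Let
$$\Phi(\lambda)=\lambda\quad(\lambda\le\lambda_c),\qquad\Phi(\lambda)=4\tau(e_1)-\frac{4\tau(e_1)^2-|\mathcal W|}{\lambda}\quad(\lambda\ge\lambda_c).$$
A $*$-path is a path of vertices that may take diagonal steps. Call $x$ *$k$-low* if a $*$-path in $\{\varphi<k\}$ leads from $x$ to distance $\lfloor L^{2/5}\rfloor$. Define *$k$-high* in the same way with $\{\varphi\ge k\}$.

**Theorem 1.2.** *Fix $\beta>\beta_{\rm R}$, and let $h=h(L)$ satisfy $\lambda_h(L)\to\lambda\in(0,\infty)$. The following hold uniformly over finite $D\supset\Lambda_L$, for the model $\hat\pi^h_D$ with boundary height $h$ and no floor.*

*(a) $\displaystyle-\frac1L\log\hat\pi^h_D(\varphi\ge0\text{ on }\Lambda_L)\to\sum_{j\ge1}\Phi(e^{-4\beta j}\lambda)$.*

*(b) Fix $\eta>0$ and $j\ge1$ with $\lambda':=e^{-4\beta j}\lambda\ne\lambda_c$, and let $k=h+j$. There is $c>0$ such that, for large $L$ and conditionally on $\varphi\ge0$ on $\Lambda_L$, the following has probability at least $1-e^{-cL}$: at most $\eta L^2$ vertices of $LE_{\lambda'}$ are $k$-low, and at most $\eta L^2$ vertices of $\Lambda_L\setminus LE_{\lambda'}$ are $k$-high.*

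Our last result shows that the hypothesis $\beta>\beta_{\rm R}$ is sharp, and that the height is discontinuous at $\beta_{\rm R}$.

**Theorem 1.3.** *Fix $0<\beta\le\beta_{\rm R}$. Under $\pi^0_{\Lambda_L}$, w.h.p. all but $o(L^2)$ sites of $\Lambda_L$ have height at least $\frac1{2\beta}\log L-\frac3\beta\log\log L$, and $\max\varphi\le C_\beta\log L$.*

The proofs use a random-cluster representation $\omega^a$ for each $a\in\frac12\mathbb Z$, based on the absolute-value-FKG property of Lammers and Ott [LO]. The two kinds of levels play different roles.

- At half-integer levels, level lines are dual paths, and free boundary conditions are extremal. This lets us decouple distant pieces of one line.
- At integer levels, the representation is monotone in the domain. This shows that a level line gains nothing, to leading order, by sticking to the boundary or to the line below it. At low temperature, such pinning is a central difficulty (see [CKL]).

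The external inputs are Lammers' dichotomy theorem [Lam] and Sheffield's uniqueness theorem [She]. Positivity of $\tau$ is closely related to the link between mass and surface tension found by Durand and Lammers [DL]; we prove it directly. Our covering and surgery arguments follow the non-perturbative theory of the Wulff construction [BIV, Cer, CP]. The sets $E_\lambda$ were found by Schonmann and Shlosman [SS] for the Ising model in a weak field.

**Remark 1.4.** Theorem 1.1 does not assert that the macroscopic $k$-level line is unique, and it does not decide the case $\lambda=\lambda_c$. It also leaves the fluctuations open.

**Question 1.5.** Are the fluctuations of the top level line along the sides of order $L^{1/3}$ for every $\beta>\beta_{\rm R}$?

Section 2 develops the basic tools. Section 3 deduces Theorem 1.1 from Theorem 1.2. Section 4 computes the cost of one level line, and Section 5 uses this to prove Theorem 1.2. Section 6 treats the rough phase. A geometric lemma is proved in Appendix A.

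## 2. Monotonicity, random-cluster representations, and the localized phase

Distances are in $\ell^\infty$, except that discs are Euclidean. Let $B_n(x)$ be the square of radius $n$ around $x$, and $\partial B_n(x)$ the set of vertices at distance exactly $n$. We identify subsets of $\mathbb R^2$ with their lattice points. Constants $c,C>0$ may change from line to line.

A *circuit* is a simple nearest-neighbor cycle. For any vertex set $S$, an annulus is either crossed by a $*$-path in $S$ or contains a circuit in $S^c$ around its hole. Conditioning on an outermost circuit always includes everything on and outside it.

### 2.1. Monotonicity and log-concavity

For finite $D$, let $\mathcal E(D)$ be the set of edges meeting $D$. For $\xi:\mathbb Z^2\to\frac12\mathbb Z$, let $\hat\pi_D^\xi$ be the law on functions that are integer on $D$ and equal $\xi$ off $D$, with weight $\exp(-\beta\sum_{xy\in\mathcal E(D)}|\varphi_x-\varphi_y|)$. Its partition function is $\hat Z_D^\xi$. For $\Lambda\subset D$, set
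$$\pi^\xi_{D,\Lambda}=\hat\pi_D^\xi(\,\cdot\mid\varphi\ge0\text{ on }\Lambda),\qquad\pi_D^\xi=\pi^\xi_{D,D}.$$
These measures satisfy the FKG lattice condition. They increase with $\xi$, with $\Lambda$, and with the height of the floor. Also, $\pi_D^0$ increases with $D$.

**Lemma 2.1.** *Let $\xi$ be integer-valued.*

*(a) For $T\subset D$, the sequence $k\mapsto\pi^\xi_{D,\Lambda}(\varphi\ge k\text{ on }T)$ is log-concave.*

*(b) For $j\ge0$ and $N\ge1$,*
$$\hat\pi_D^\xi\big(\varphi\ge0\text{ on }\Lambda,\ \#\{x\in\Lambda:\varphi_x\le j\}\ge N\big)\le2\exp\big(-\tfrac14Ne^{-4\beta(j+1)}\big).$$

*Proof.* (a) (Compare [She, Ch. 8].) The map $(\varphi,\psi)\mapsto(\varphi\vee(\psi-1),(\varphi+1)\wedge\psi)$ preserves the boundary condition and the floor, and does not decrease the product of the weights. If $\varphi\ge k-1$ and $\psi\ge k+1$ on $T$, then both images are at least $k$ on $T$. The claim follows from the four functions theorem.

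(b) Let $q=e^{-4\beta(j+1)}$. Given the odd sites, the even sites are independent. Lowering an even site $x$ by $j+1$ shows that, conditionally, $\mathbb P(\varphi_x<0)\ge q\,\mathbb P(0\le\varphi_x\le j)$. Hence $\mathbb E[\mathbf 1_{\varphi_x\ge0}(1+q\mathbf 1_{\varphi_x\le j})]\le1$. The same holds with the parities exchanged. One parity class contains $N/2$ of the sites counted, so Markov's inequality gives the bound $2(1+q)^{-N/2}$. ∎

### 2.2. The representation at level $a$

Give the edges independent exponential marks $\chi_e$ of rate $2\beta$. For $e=xy$, let $J_e$ be the interval with endpoints $\varphi_x,\varphi_y$. For $a\in\frac12\mathbb Z$, call $e$ *$a$-closed* if $\operatorname{dist}(a,J_e)\le\chi_e$, and let $\omega^a$ be the set of the remaining, *$a$-open*, edges. An *$a$-dual path* is a path of the dual lattice that crosses only $a$-closed edges. Every $k$-level line is a $(k-\frac12)$-dual path.

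Write $X_x=|\varphi_x-a|$ and integrate out the marks. A closed edge $xy$ has weight $e^{-\beta(X_x+X_y)}$, whatever the signs of $\varphi-a$ at its ends. An open edge requires equal signs and has weight $e^{-\beta(X_x+X_y)}(e^{2\beta(X_x\wedge X_y)}-1)$.

Suppose that $\xi\ge a$ everywhere or $\xi\le a$ everywhere, and put $\zeta=|\xi-a|$. Then under $\hat\pi_D^\xi$ the pair $(X,\omega^a)$ has law
$$\rho_D^\zeta(X,\omega)\propto2^{\kappa(\omega)}\prod_{x\in D}e^{-4\beta X_x}2^{-\mathbf 1\{X_x=0\}}\prod_{xy\in\omega}\big(e^{2\beta(X_x\wedge X_y)}-1\big).\tag{2.1}$$
Here $\omega\subset\mathcal E(D)$, $X=\zeta$ off $D$, and $\kappa(\omega)$ counts the clusters contained in $D$. Given $(X,\omega)$, the signs of $\varphi-a$ on these clusters are independent and uniform.

The *free* measure $\rho_D^{\rm f}$ has $\zeta\equiv0$. For half-integer $a$, the *wired* measure $\rho_D^{\rm w}$ has $\zeta\equiv\frac12$; for $a=\frac12$ it corresponds to $\hat\pi_D^0$.

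**Lemma 2.2.**

*(a) $\rho_D^\zeta$ is positively associated, also after fixing any of its coordinates. It is increasing in $\zeta$ and in the values fixed.*

*(b) Let $V\subset D$. Given $X$ off $V$ and $\omega$ off $\mathcal E(V)$, the configuration in $V$ dominates $\rho_V^{\rm f}$. Hence decreasing events $A_i$ that depend on the edges inside disjoint sets $V_i\subset D$ satisfy $\rho_D^\zeta(\bigcap A_i)\le\prod\rho^{\rm f}_{V_i}(A_i)$.*

*(c) Let $a\in\mathbb Z$. The law of $(X,\omega^a)$ under $\hat\pi_D^a$ increases with $D$. Under any $\hat\pi_D^\xi$, reveal the $\omega^a$-clusters, with their heights, of a set containing $D^c$. Then the heights on the unrevealed set $V$ have law $\hat\pi_V^a$.*

*(d) Let $a\in\mathbb Z+\frac12$. Given an outermost open circuit with interior $V\subset D$, the configuration in $V$ dominates $\rho_V^{\rm w}$.*

*Proof.* The function $\kappa$ is supermodular. Each factor $(e^{2\beta(X_x\wedge X_y)}-1)^{\omega_{xy}}$ is log-supermodular in $(X_x,X_y,\omega_{xy})$, because its base is an increasing function of a minimum. So (2.1) satisfies the lattice condition jointly in $(\zeta,X,\omega)$, which gives (a).

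For (b), condition further on the decreasing event that all edges between $V$ and $V^c$ are closed. The result is $\rho_V^{\rm f}$. The first claim of (c) is a case of (b). The second holds because a closed edge acts on each endpoint as a boundary value $a$. In (d), the conditional law is $\rho_V^\zeta$ with $\zeta\ge\frac12$. ∎

### 2.3. Known inputs

**Theorem 2.3** (Lammers [Lam], "Sharpness" and "Effective temperature gap").

*(a) If $\beta>\beta_{\rm R}$, then $\hat\pi_D^0$ converges as $D\uparrow\mathbb Z^2$ to an ergodic measure $\mu$. Under $\mu$, $\varphi_0$ has exponential tails and $\operatorname{Cov}(\varphi_x,\varphi_y)\le Ce^{-c|x-y|}$.*

*(b) If $\beta\le\beta_{\rm R}$, $n\ge8000$ and $1\le\ell\le n/8$, then under $\hat\pi^0_{B_{n-1}}$ the average of $\varphi$ over $\partial B_{\ell-1}$ has variance at least $c\log(n/\ell)$.*

**Theorem 2.4** (Sheffield [She, Ch. 8–9]). *For a convex nearest-neighbor potential on $\mathbb Z^2$, such as the SOS potential, there is a unique ergodic gradient Gibbs measure of slope zero and finite specific free energy.*

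From here through Section 5, $\beta>\beta_{\rm R}$. An ergodic Gibbs measure with $\mathbb E|\varphi_0|<\infty$ has the same gradient law as $\mu$, by Theorem 2.4. Its heights are recovered from their gradients and their spatial average, which is a constant. Therefore:

$$\text{every translation-invariant Gibbs measure with }\mathbb E|\varphi_0|<\infty\text{ is a mixture of the shifts }\mu+k,\ k\in\mathbb Z.\tag{2.2}$$

By Lemma 2.2(c), $(|\varphi|,\omega^0)$ under any $\hat\pi_D^0$ is dominated by its law under $\mu$. In particular,
$$\hat\pi_D^0(\varphi_x=0)\ge q_0:=\mu(\varphi_0=0)>0,\qquad\hat\pi_D^k(\varphi_x<0)\le p_k:=\mu(\varphi_0<-k)\quad(k\ge0).\tag{2.3}$$
Under $\hat\pi_D^0$ we have $\mathbb E[\varphi_x\varphi_y]=\mathbb E[|\varphi_x\varphi_y|;\,x\leftrightarrow y\text{ in }\omega^0]$. So Theorem 2.3(a) gives, under $\mu$ and under every $\hat\pi_D^0$,
$$\mathbb P(\text{the }\omega^0\text{-cluster of }x\text{ reaches distance }t)\le Ce^{-ct}.\tag{2.4}$$
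Positive association and the product bound of Lemma 2.2(b) pass to $\mu$ in the limit.

**Lemma 2.5.** *If $\operatorname{dist}(S,D^c)\ge t$, then the laws of $\varphi|_S$ under $\hat\pi_D^0$ and $\mu$ are within $C|S|e^{-ct}$ in total variation.*

*Proof.* Let $D'\supset D$. Couple $\omega^0$ under $\hat\pi_D^0$ and $\hat\pi_{D'}^0$ monotonically, edge by edge, while exploring the cluster of $D^c$ in the larger configuration. The unexplored set $V$ is bounded by edges that are closed in both. Both fields therefore have law $\hat\pi_V^0$ there, and we may take them equal. By (2.4), $S\subset V$ except with probability $C|S|e^{-ct}$. Now let $D'\uparrow\mathbb Z^2$. ∎

### 2.4. Positivity of the step free energy

When no level is specified, "open", "closed" and "dual" refer to $a=\frac12$. Write $x\overset*\leftrightarrow y$ if the dual vertices $x,y$ are joined by a dual path, and let $o^*=(\frac12,\frac12)$. By (2.3), under $\mu$ or $\hat\pi_D^0$ each edge is closed with probability at least $q_0e^{-\beta}$. By positive association and subadditivity,
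$$\tau(v):=-\lim_{n\to\infty}\tfrac1n\log\mu\big(o^*\overset*\leftrightarrow o^*+\lfloor nv\rfloor\big)$$
exists and is a seminorm with the symmetries of $\mathbb Z^2$. Moreover,
$$\mu(x\overset*\leftrightarrow y)\le e^{-\tau(x-y)}.\tag{2.5}$$
We take this as the definition of $\tau$. Proposition 4.3 shows that it agrees with (1.2). Let $\operatorname{Per}(E)$ be the perimeter of $E$ measured with $\tau$, a segment being counted twice.

**Lemma 2.6.** *Let $E\subset\mathbb R^2$ be compact and convex, and let $\epsilon>0$. Let $L$ be large and let $D$ contain the $\epsilon L$-neighborhood of $LE$. With $\hat\pi_D^0$-probability at least $e^{-L(\operatorname{Per}(E)+\epsilon)}$, this neighborhood contains a dual circuit surrounding $LE$.*

*Proof.* Take a convex polygon $P$ with rational vertices that contains $E$ in its interior, lies within $\epsilon/2$ of $E$, and has $\operatorname{Per}(P)\le\operatorname{Per}(E)+\epsilon/2$. Fix a small $\epsilon'$. For each side of $P$ there are an integer vector $v$ parallel to it and a radius $R$ such that
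$$\mu(o^*\overset*\leftrightarrow o^*+v\text{ in }B_R)>e^{-\tau(v)-\epsilon'|v|}.$$
By Lemma 2.5, the same bound holds under $\hat\pi_D^0$ for the translates of this event along $L\partial P$. Concatenate these translates, and close $O(1)$ further edges at each corner. The resulting dual walk stays within $O(1)$ of $L\partial P$ and winds around $LE$. Positive association gives the bound. ∎

**Proposition 2.7.** *$\tau$ is a norm.*

*Proof.* Let $I=\{1,\dots,L\}\times\{0\}$, let $D$ be a large box, and let $Y=\sum_{x\in I}\operatorname{sgn}(\varphi_x-\frac12)$. Given a dual circuit around $I$, the variable $Y$ is symmetric. By Lemma 2.6,
$$\hat\pi_D^0(Y\ge0)\ge e^{-(2\tau(e_1)+o(1))L}.$$

For an upper bound, repeatedly reveal the $\omega^0$-cluster of the first unrevealed vertex $x\in I$. Let $N$ be the number of its vertices in $I$, and $\Delta$ their contribution to $Y$. By Lemma 2.2(c), (2.3) and (2.4), the following hold conditionally on the past:

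- $N$ has a uniform exponential tail.
- With probability at least $q_0$ we have $\varphi_x=0$, and then $\Delta=-1$.
- Otherwise $\Delta=\pm N$ with a uniform sign.

So for a small fixed $t>0$, $\mathbb E[e^{t\Delta+t^2N}\mid\text{past}]\le1-q_0t+Ct^2\le1$. The $N$'s sum to $L$, whence $\hat\pi_D^0(Y\ge0)\le e^{-t^2L}$.

Thus $\tau(e_1)\ge t^2/2$. By symmetry and convexity, $\tau(v)\ge\tau(e_1)\|v\|_\infty$. ∎

**Corollary 2.8.** *Under $\mu$, or under $\hat\pi_D^0$ with $D\supset B_{3t}(x)$, a $*$-path in $\{\varphi\ge1\}$ leads from $x$ to distance $t$ with probability at most $Ce^{-ct}$. The same holds for $\{\varphi\le-1\}$.*

*Proof.* By Lemma 2.5 it suffices to treat $\mu$. By (2.5), almost surely every box is surrounded by an open circuit, and $\varphi-\frac12$ has constant sign on such a circuit. So $\{\varphi\ge1\}$ and $\{\varphi\le-1\}$ cannot both contain infinite $*$-paths. By symmetry and ergodicity, neither does.

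The outer boundary of a finite $*$-cluster of $\{\varphi\ge1\}$ is a connected union of dual paths. The bound now follows from (2.5) and a union bound. ∎

### 2.5. Spikes

For large $\beta$, the next result is in [CLMST16].

**Proposition 2.9.** *The limit $c_\infty$ exists in $(0,\infty)$. Consequently $Lp_k=(1+o(1))\sum_{j>k}\lambda_j(L)$ as $k\to\infty$.*

*Proof.* Raising one site by one unit costs at most $4\beta$. So $e^{4\beta h}\mu(\varphi_0\ge h)$ is positive and nondecreasing, and we must show that it is bounded.

Let $a_1\le\dots\le a_4$ be the heights of the neighbors of $0$. Comparing with the value $\varphi_0=a_2$, the conditional probability of $\varphi_0=h$ is at most $e^{-4\beta h+2\beta(a_3+a_4)}$. It therefore suffices to prove that
$$\mu[e^{2\beta(\varphi_y+\varphi_z)}]<\infty\quad\text{for distinct neighbors }y,z\text{ of }0.\tag{2.6}$$

Fix $R$. Let $\mathcal S$ be the finite family of connected sets with fewer than $R$ vertices that meet $\{y,z\}$. For $S\in\mathcal S$, let $n_S$ count the $k\ge1$ for which $S$ is a component of $\{\varphi\ge k\}$. Let $N_y$ count the $k\ge1$ for which the component of $y$ in $\{\varphi\ge k\}$ has at least $R$ vertices. Then
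$$\varphi_y+\varphi_z\le\Sigma+N_y+N_z,\qquad\Sigma:=\sum_{S\in\mathcal S}n_S\,|S\cap\{y,z\}|.$$

*Small layers.* Write $|\partial S|$ for the size of the edge boundary of $S$. On the event $\{n_S=j_S\ \forall S\in\mathcal S\}$, subtracting $\sum j_S\mathbf 1_S$ lowers $\sum|\nabla\varphi|$ by exactly $\sum j_S|\partial S|$. So this event has probability at most $e^{-\beta\sum j_S|\partial S|}$. We always have $|\partial S|\ge4$, and $|\partial S|\ge8$ if $S$ contains both $y$ and $z$. Hence $\mu[e^{3\beta\Sigma}]<\infty$.

*Large layers.* Let $T\ni y$ be connected with $|T|=R$, and put $P_k=\mu(\varphi\ge k\text{ on }T)$. Corollary 2.8 gives $P_1\le Ce^{-c\sqrt R}$. Exponential tails give $P_{-j}\ge\frac12$ for $j=\lceil C\log R\rceil$. By Lemma 2.1(a), once $R$ is large,
$$P_{k+1}/P_k\le(2P_1)^{1/(j+1)}\le e^{-13\beta}\qquad\text{for all }k\ge0.$$
Summing over the finitely many $T$ gives $\mu[e^{12\beta N_y}]<\infty$, and likewise for $z$. Hölder's inequality with exponents $\frac32,6,6$ yields (2.6). ∎

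## 3. Proof of Theorem 1.1 modulo Theorem 1.2

Let $t_L=\lfloor\frac14\log^2L\rfloor$. Theorem 1.1 will follow from the next proposition.

**Proposition 3.1.** *Let $\lambda_k(L)\to\lambda\in(0,\infty)\setminus\{\lambda_c\}$, and let $\epsilon>0$. Under $\pi^0_{\Lambda_L}$, w.h.p.:*

*(a) no $*$-path in $\{\varphi<k\}$ leads to distance $t_L$ from a vertex at distance at least $\epsilon L$ from $(LE_\lambda)^c$;*

*(b) no $*$-path in $\{\varphi\ge k\}$ leads to distance $t_L$ from a vertex at distance at least $\epsilon L$ from $LE_\lambda$ (from any vertex, if $E_\lambda=\emptyset$).*

*Proof of Theorem 1.1.* The claims about (1.2) are Propositions 2.7, 2.9 and 4.3.

A $k$-level line has a $*$-path in $\{\varphi\ge k\}$ along one side and a $*$-path in $\{\varphi<k\}$ along the other. This gives (i). For $\lambda>\lambda_c$, it confines every macroscopic $k$-level line to within $\epsilon L+1$ of $L\partial E_\lambda$. By (a), a circuit in $\{\varphi\ge k\}$ surrounds all points at distance at least $2\epsilon L$ from $(LE_\lambda)^c$. That circuit is in turn surrounded by a $k$-level line. This gives (ii).

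For (iii), apply (a) at level $k$ and (b) at level $k+1$. W.h.p. the annulus $B_{3t_L}(x_L)\setminus B_{t_L}(x_L)$ contains a circuit in $\{\varphi\ge k\}$ and one in $\{\varphi\le k\}$. Inside the outermost circuit of the first kind, the field dominates some $\hat\pi_V^k$. Inside the outermost one of the second kind, it is dominated by some $\pi_V^k$, which is within $|V|p_k=o(1)$ of $\hat\pi_V^k$. By Lemma 2.5, the probabilities of increasing local events converge as claimed. ∎

### 3.1. From densities to paths

Theorem 1.2(b) allows a few thin paths of the wrong height. We remove them by surgery.

Let $S$ be either $\{\varphi<k\}$ or $\{\varphi\ge k\}$, with $k\ge1$. Let $A_n=A_n(z)$ be the event that $S$ contains a $*$-path from $\partial B_n(z)$ to $\partial B_{2n}(z)$. Call $x\in B_{4n}(z)$ *marked* if a $*$-path in $S$ leads from $x$ to distance $2n$, and set
$$W=\sum_{x\text{ marked}}(1+|\varphi_x-k|).$$

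**Lemma 3.2.** *Let $\nu=\pi^\xi_{D,\Lambda}$, and suppose that $S\cap B_{4n}(z)\subset D$ almost surely. For each $\epsilon>0$ there is $\theta=\theta(\beta,\epsilon)>0$ such that, for large $n$,*
$$\nu(A_n,\ W\le\theta n^2)\le e^{\epsilon n}\,\nu(A_n\setminus A_{3n}).$$

*Proof.* If $W\le\theta n^2$, then some $\partial B_t(z)$ with $3n\le t\le4n$ contributes at most $\theta n$ to $W$. Move the heights of its marked vertices to the nearest value outside $S$, which is $k$ or $k-1$. This respects the floor, preserves $A_n$ and destroys $A_{3n}$. The weight drops by a factor of at most $e^{4\beta\theta n}$. Each configuration has at most $(n+1)\binom{32n+\lfloor\theta n\rfloor}{\lfloor\theta n\rfloor}$ preimages. ∎

**Lemma 3.3.** *In the setting of Theorem 1.2(b), let $\lambda'>\lambda_c$ and $S=\{\varphi<k\}$. Suppose $x+[-7r,7r]^2\subset E_{\lambda'}$, $z/L\to x$ and $n=\lfloor rL\rfloor$. Then $\pi^h_{D,\Lambda_L}(A_n(z))\le e^{-cL}$ for large $L$, uniformly in $D$.*

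*Proof.* If $A_{3n}$ fails, a circuit in $\{\varphi\ge k\}\cap B_{6n}(z)$ surrounds $B_{3n-1}(z)$. Inside the outermost one, the field dominates $\hat\pi_V^k$. By Corollary 2.8, $A_n\setminus A_{3n}$ has probability at most $Ce^{-cn}$. By Lemma 3.2, it remains to show that $W>\theta n^2$ is exponentially unlikely for each $\theta>0$.

By Theorem 1.2(a), the floor has $\hat\pi_D^h$-probability at least $e^{-CL}$. Since $e^{4\beta k}\asymp L$, Lemma 2.1(b) shows that, with conditional probability at least $1-e^{-L}$,
$$\#\{y\in\Lambda_L:\varphi_y\le i\}\le CL^2e^{-4\beta(k-i)}\qquad\text{for all }0\le i\le k.$$
Marked vertices are $k$-low. On this event and the event of Theorem 1.2(b), we therefore have $W\le(J+1)\eta L^2+Ce^{-4\beta J}L^2$ for every $J$. Choose $J$ large and then $\eta$ small. ∎

### 3.2. Proof of Proposition 3.1(a)

We may assume $\lambda>\lambda_c$.

*Step 1: gaining one level.* We claim that there is $A$ such that, whenever $j\ge0$, $t\ge Ae^{4\beta j}$ and $D\supset B_{At}(x)$,
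$$\pi_D^j\big(\text{a }*\text{-path in }\{\varphi\le j\}\text{ leads from }x\text{ to distance }t\big)\le Ce^{-ct}.\tag{3.1}$$
Fix $r$ so that $E_{\lambda_c}$ contains the square of radius $7r$ around the center of $Q$. Let $\Lambda$ be a square of side $\ell=\lfloor t/2r\rfloor$ centered at $x$. For large $A$ we have $\Lambda\subset D$ and $\lambda_{j+1}(\ell)\ge2\lambda_c$.

Let $h\ge j$ be maximal with $\lambda_{h+1}(\ell)\ge2\lambda_c$. Under $\pi_D^j$, the field $\varphi+h-j$ dominates $\pi^h_{D,\Lambda}$. Hence Lemma 3.3, with $k=h+1$, gives an exponential bound along every sequence on which $\lambda_{h+1}(\ell)$ converges. Since $\lambda_{h+1}(\ell)\in[2\lambda_c,2e^{4\beta}\lambda_c]$, (3.1) follows by compactness.

*Step 2: climbing from height $0$.* Put $u_j=\lceil\max(Ae^{4\beta j},\log^2L)\rceil$, $d_0=0$ and $d_{j+1}=d_j+(A+2)u_j$. Let $G_j$ be the event that a circuit in $\{\varphi\ge j\}$ surrounds all vertices at distance more than $d_j$ from $\Lambda_L^c$. For $j=0$ we use the boundary of the box.

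Inside the outermost such circuit, the field dominates some $\pi_V^j$. By (3.1), $\pi^0_{\Lambda_L}(G_j\setminus G_{j+1})\le CL^2e^{-c\log^2L}$.

Fix $\epsilon'>0$ and let $h=k-M$. For a large constant $M$, we have $d_h\le C(e^{4\beta h}+\log^3L)\le\epsilon'L/3$. Let $\Lambda'$ be the square of side $\lfloor(1-\epsilon')L\rfloor$ concentric with $\Lambda_L$. Then $G_h$ holds w.h.p., and given its outermost circuit, the field dominates $\pi^h_{V,\Lambda'}$ for some $V\supset\Lambda'$.

*Step 3: reaching height $k$.* Let $K$ be the convex set of points at distance at least $\epsilon/2$ from $E_\lambda^c$. For small $\epsilon'$ we have $(1-\epsilon')\lambda>\lambda_c$, and the limit shape of level $k$ in $\Lambda'$ contains a macroscopic neighborhood of $LK$.

Cover $\partial K$ by finitely many small squares and apply Lemma 3.3 to each. W.h.p. a circuit in $\{\varphi\ge k\}$ then surrounds $LK$. Inside the outermost one, the field dominates some $\hat\pi^k_{V'}$. Corollary 2.8 and a union bound finish the proof. ∎

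### 3.3. Proof of Proposition 3.1(b)

*Step 1: a moment bound.* We claim that
$$\max_x\pi^0_{\Lambda_L}\big[((\varphi_x-k)^+)^2\big]\le C.\tag{3.2}$$
Choose $h'=k+O(1)$ with $\lim\lambda_{h'+1}(3L)<\lambda_c$, and let $\nu=\pi^{h'}_{\Lambda_{3L}}$. By monotonicity, any $\varphi_x$ under $\pi^0_{\Lambda_L}$ is dominated by $\varphi_y$ under $\nu$, for every $y$ in the central $L\times L$ square.

By Theorem 1.2(b), some such $y$ is $(h'+1)$-high with probability $o(1)$. If it is not high, then either $\varphi_y\le h'$, or $y$ is surrounded by a circuit in $\{\varphi\le h'\}$ within distance $O(L^{2/5})$. Inside the outermost such circuit, the field is dominated by $\pi_V^{h'}$, where $|V|p_{h'}=o(1)$. So $\nu(\varphi_y\ge h'+C_1)\le\frac14$ for a constant $C_1$.

On the other hand, $\nu(\varphi_y\ge h')\ge\frac12$, because $\nu$ dominates the symmetric measure with no floor. By Lemma 2.1(a), $\varphi_y-h'$ has a uniform exponential upper tail. This proves (3.2).

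*Step 2: an estimate at every scale.* Let $S=\{\varphi\ge k\}$. If $A_{3n}(z)$ fails, a circuit in $\{\varphi<k\}\cap B_{6n}(z)$ surrounds $B_{3n-1}(z)$. It may use vertices outside $\Lambda_L$. Inside the outermost one, the field is dominated by $\pi_V^{k-1}$, since pinning sites to $0$ is a decreasing condition.

By FKG and (2.3), $\hat\pi_V^{k-1}(\varphi\ge0)\ge e^{-Cn^2/L}$. So by Corollary 2.8 there is $r_0>0$ with
$$\pi^0_{\Lambda_L}\big(A_n(z)\setminus A_{3n}(z)\big)\le Ce^{-cn}\qquad\text{for all }z\text{ and all }n\le r_0L.\tag{3.3}$$

*Step 3: conclusion.* Let $r=\min(r_0,\epsilon)/100$ and $n=\lfloor rL\rfloor$. Let $z$ be at distance at least $\epsilon L/2$ from $LE_\lambda$. The measure $\pi^0_{\Lambda_L}$ is dominated by $\pi^{k-1}_{\Lambda_L}$, so by Theorem 1.2(b) the expected number of marked vertices is $o(L^2)$. With (3.2) and Cauchy–Schwarz, $\mathbb EW=o(L^2)$. By Lemma 3.2 and (3.3), $A_n(z)$ fails w.h.p.

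Using finitely many such $z$, we see that w.h.p. no $*$-path in $S$ of diameter above $4rL$ contains a vertex at distance $\epsilon L/2$ or more from $LE_\lambda$. On this event, suppose that (b) fails at a vertex $z$. Then $A_n(z)$ holds for $n=\lfloor t_L/2\rfloor$, and it fails for all $n\in(4rL,12rL]$. So $A_n(z)\setminus A_{3n}(z)$ holds for some $\lfloor t_L/2\rfloor\le n\le4rL$. By (3.3) and a union bound, this has probability $o(1)$. ∎

## 4. The cost of a single level line

In this section the level is $a=\frac12$. The measures (2.1) are the same at all half-integer levels.

### 4.1. Free boundary conditions

A free boundary holds the surface at height $\frac12$. We must rule out that it induces a different phase.

**Proposition 4.1.** *Under $\rho^{\rm f}_{B_{2t}}$, a dual path leads from $o^*$ to distance $t$ with probability at most $Ce^{-ct}$.*

*Proof.* Let $A$ be the event that a dual path joins $B_n$ to $B_{2n}^c$. We first show that $\rho^{\rm f}_{B_{5n}}(A)\to0$.

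The measure $\hat\pi^{1/2}_{B_{5n}}$ lies between $\hat\pi^0_{B_{5n}}$ and $\hat\pi^1_{B_{5n}}$. So the averages of its translates by the vectors of $B_{4n+1}$ are tight. Every limit point is a translation-invariant Gibbs measure between $\mu$ and $\mu+1$. By (2.2) it is a mixture of these two, and under both of them dual clusters are finite.

Hence the expected number of dual vertices in $B_{4n+1}$ joined to the boundary of $B_{5n}$ is $o(n^2)$. Choose $r\in[3n,4n]$ so that the set $T$ of such vertices on $\partial[-r-\frac12,r+\frac12]^2$ has $\mathbb E|T|=o(n)$.

On $A\cap\{|T|\le\theta n\}$, open all edges whose duals meet $T$. Since $X\ge\frac12$, each opening multiplies the weight (2.1) by at least $(e^\beta-1)/2$. Each configuration has at most $\sum_{j\le\theta n}\binom{Cn}{j}16^j$ preimages. In the new configuration $A$ still occurs, and an open circuit surrounds $B_{3n}$. By Lemma 2.2(d),
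$$\rho^{\rm f}_{B_{5n}}(A,\ |T|\le\theta n)\le e^{\epsilon(\theta)n}\max_{V\supset B_{3n}}\rho_V^{\rm w}(A),$$
where $\epsilon(\theta)\to0$ as $\theta\to0$. The maximum is at most $Ce^{-cn}$, by Lemma 2.5, (2.5) and Proposition 2.7. Taking $\theta$ small gives $\rho^{\rm f}_{B_{5n}}(A)\to0$.

Now fix $n$ such that $\epsilon_0:=\rho^{\rm f}_{B_{5n}}(A)$ is small. For $t\gg n$, a dual path to distance $t$ yields a self-avoiding $*$-path of $j=\lfloor t/2n\rfloor$ points of $n\mathbb Z^2$, starting at $0$, at each of which the translate of $A$ occurs. At least $j/121$ of the corresponding translates of $B_{5n}$ are disjoint. By Lemma 2.2(b), the probability is at most $8^j\epsilon_0^{j/121}$. ∎

By Lemma 2.2(b), the same bound holds under any $\rho_D^\zeta$ at points farther than $2t+1$ from $D^c$. In particular, an annulus in $D$ of width $w$ and diameter $d$ contains an open circuit around its hole except with probability $Cd^2e^{-cw}$, whatever the edges outside it.

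**Corollary 4.2.** *Lemma 2.6 remains true with "dual circuit" replaced by "circuit in $\{\varphi\ge1\}$".*

*Proof.* Apply Lemma 2.6 to a small neighborhood of $E$. Given the dual circuit, w.h.p. an open circuit inside it surrounds $LE$. The cluster of this open circuit does not reach $D^c$, so its sign is positive with probability $\frac12$. ∎

### 4.2. A sharp crossing estimate

Fix a unit vector $v$ and a small $\epsilon>0$. For $z\in\mathbb R^2$, let $O^i$ be the disc of radius $(1+i\epsilon)n$ around $z$. Let $A$ be the event that a dual path in $O^1$ joins the discs of radius $\epsilon n$ around $z-nv$ and $z+nv$.

Let $\xi$ be the indicator of a half-plane bounded by $z+\mathbb Rv$, and put $g(V)=\hat Z_V^\xi/\hat Z_V^0$. The edges across which $\xi$ changes form a bi-infinite path of the dual lattice, the *staircase*.

**Proposition 4.3.** *There is $C=C(\beta)$ such that, for large $n$ and uniformly in $z$,*
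$$e^{-2n\tau(v)-C\epsilon n}\le\rho^{\rm f}_{O^3}(A)\le e^{C\epsilon n}g(O^3)\le e^{-2n\tau(v)+2C\epsilon n}.$$
*In particular, $\tau$ is given by (1.2).*

*Proof.* We start with two properties of $g$. Summing over signs as in (2.1) gives
$$g(V)=\rho_V^{\rm w}(\mathsf S_V),\tag{4.1}$$
where $\mathsf S_V$ is the event that no open path in $\mathcal E(V)$ joins two vertices of $V^c$ with different values of $\xi$. Next, if $V\subset V'$, then
$$g(V)\le e^{\beta N}g(V'),\tag{4.2}$$
where $N$ is the number of staircase edges in $\mathcal E(V')\setminus\mathcal E(V)$. It suffices to check this for $V'=V\cup\{x\}$, in which case
$$\frac{g(V)}{e^{\beta N}g(V')}=\frac{\hat\pi^\xi_{V'}(\varphi_x=\xi_x)}{\hat\pi^0_{V'}(\varphi_x=0)}.$$
This ratio is at most $1$, by monotonicity in $\zeta$ at the integer level $a=\xi_x$.

*First inequality.* We have $\rho^{\rm f}_{O^3}(A)\ge\mu(A)$. The latter is bounded below by concatenation, as in Lemma 2.6.

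*Second inequality.* Given $A$, the annulus $O^3\setminus O^2$ contains an open circuit with probability at least $\frac12$. By Lemma 2.2(d), $\rho^{\rm f}_{O^3}(A)\le2\rho_V^{\rm w}(A)$ for some $V$ with $O^2\subset V\subset O^3$.

Fix the most likely pair of endpoints of the dual path. From each endpoint, take a route of length $O(\epsilon n)$ inside $O^2$ to the staircase, and then follow the staircase outward. Require the $O(\epsilon n)$ edges of $\mathcal E(V)$ on these routes to be closed. By positive association, this costs a factor $e^{-C\epsilon n}$.

We now have a bi-infinite walk of the dual lattice that equals the staircase outside $O^2$ and crosses no open edge of $\mathcal E(V)$. This forces $\mathsf S_V$. By (4.1) and (4.2), $\rho_V^{\rm w}(A)\le e^{C\epsilon n}g(O^3)$.

*Third inequality.* Under $\mu$, let $V'$ be the set of vertices not joined in $\omega^0$ to the complement of $O^4$. By (2.4), $V'\supset O^3$ with probability at least $\frac12$. Given $V'$, the heights in it have law $\hat\pi^0_{V'}$, and the marks inside it are unconditioned.

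An edge $xy$ with $x\notin V'$ and $y\in V'$ is $0$-closed. If $\varphi_y\ge1$, it is then also $\frac12$-closed. Otherwise it is $\frac12$-closed with probability at least $e^{-\beta}$, by lack of memory. Under $\hat\pi^0_{V'}$ these two probabilities are $1$ and $e^{-\beta}$. Hence, on $\{V'\supset O^3\}$,
$$\mu(\mathsf S_{V'}\mid V')\ge g(V')\ge e^{-C\epsilon n}g(O^3).$$

On $\mathsf S_{V'}$, consider $\{\xi=1\}\setminus V'$ together with the vertices joined to it by open edges of $\mathcal E(V')$. The edge boundary of this set contains a bi-infinite path between the two ends of the staircase. This path is closed in $\mathcal E(V')$ and uses only staircase edges elsewhere. So a dual path joins the two pieces of the staircase in $O^4\setminus O^3$, up to distance $2$. By (2.5), this has probability at most $Cn^2e^{-2n\tau(v)}$. ∎

### 4.3. The cost of enclosing a set

For $x\in Q$ let $f(x)=\inf\{\lambda\ge\lambda_c:x\in E_\lambda\}$, and let $f=0$ off $Q$. The following lemma is proved in Appendix A.

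**Lemma 4.4.** *Every bounded set $E$ of finite perimeter satisfies $\int_Ef\le\operatorname{Per}(E)$. For all $\lambda>0$ and measurable $V\subset Q$,*
$$\operatorname{Per}(E_\lambda)+\lambda|Q\setminus E_\lambda|=\Phi(\lambda),\qquad\int_Vf+\lambda|Q\setminus V|=\Phi(\lambda)+\int_{V\triangle E_\lambda}|f-\lambda|.$$
*The set $\{f=\lambda\}$ is null for $\lambda\ne\lambda_c$.*

In particular $\int f\le4\tau(e_1)$. Let $s=\lfloor L^{3/5}\rfloor$, and let $F$ be the union of the interiors of all dual circuits of diameter at least $s/2$.

**Proposition 4.5.** *Uniformly over measurable $U\subset Q$, we have $\mu(LU\subset F)\le\exp(-L\int_Uf+o(L))$.*

*Proof.* Fix $\epsilon>0$. Events of probability $O(e^{-5\tau(e_1)L})$ may be discarded.

*Step 1: bounded length.* By (2.5), we may assume that all dual circuits around points of $LQ$ lie in $B_{RL}$, for a large constant $R$. Tile this square by boxes of side $s$. Call a box *hit* if it meets a dual path of diameter at least $s/2$. By Proposition 4.1 and Lemma 2.2(b), any $j$ given boxes are all hit with probability at most $(Cs^2e^{-cs})^{j/9}$. So we may assume that at most $R'L/s$ boxes are hit, for a large constant $R'$. Call such configurations *regular*.

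Choose $\eta>0$ so that $\int_Sf\le\epsilon$ whenever $|S|\le(2R'+1)\eta$. Consider the dual circuits in $B_{RL}$ of diameter at least $\eta L$. Let $K_L$ be their union and $F_L$ the union of their interiors, both rescaled by $L$. A point of $(F\cap LQ)\setminus LF_L$ lies at most $\eta L$ to the left of a hit box. Therefore
$$LU\subset F\quad\text{implies}\quad|U\setminus F_L|\le2R'\eta.\tag{4.3}$$

*Step 2: compactness.* The set $K_L$ contains $\partial F_L$ and is covered by hit boxes. So $F_L$ is within area $o(1)$ of a set of Euclidean perimeter at most $4R'$. Consequently, any sequence of regular pairs $(K_L,F_L)$ with $L\to\infty$ has a subsequence that converges in the product of the Hausdorff and $L^1$ metrics. (The empty set is an isolated point for the first metric.) The set $\mathcal X$ of all such limits is compact.

Let $(K,E)\in\mathcal X$. The set $E$ has finite perimeter, and its reduced boundary $\partial^*E$ lies in $K$. The boxes meeting $LK_L$ form at most $R'/\eta$ components. By Gołąb's theorem, $K$ is thus a finite union of continua of finite length, and so it is rectifiable [Fal, Ch. 3]. Each ball of small radius $r$ centered on $K$ contains length at least $r$ of $K$. Hence the approximate tangent line, which exists at almost every point of $K$, is a true tangent line.

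*Step 3: covering.* By De Giorgi's structure theorem and the Vitali covering theorem [AFP], there are finitely many disjoint closed discs, with centers $z_i\in\partial^*E$, radii $(1+3\epsilon)r_i$ and tangent directions $v_i$, such that:

- in the $i$-th disc, $K$ lies within $\epsilon r_i/4$ of the line $z_i+\mathbb Rv_i$;
- in that disc, $E$ differs from a half-disc bounded by this line by less than $1\%$ of the area;
- $\sum_i2r_i\tau(v_i)\ge(1-4\epsilon)\operatorname{Per}(E)$.

Suppose $(K_L,F_L)$ lies in a small enough neighborhood of $(K,E)$. From the disc of radius $r_i$ around $z_i$, remove the points within $\epsilon r_i/3$ of the line. The two remaining caps avoid $K_L$. One of them lies in $F_L$ and the other is disjoint from $F_L$. So $K_L$ separates the caps within the disc, and it joins the two ends of the strip between them.

This is the event $A$ of Proposition 4.3, with $n=r_iL$. By that proposition and Lemma 2.2(b), the neighborhood has probability at most $\exp(-L(1-C\epsilon)\operatorname{Per}(E))$.

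*Step 4: conclusion.* Shrink the neighborhoods so that $|F_L\triangle E|\le\eta$ in them. Finitely many of them cover $\mathcal X$, and hence all regular pairs for large $L$. If one of them contains a configuration with $LU\subset F$, then (4.3) and Lemma 4.4 give $\operatorname{Per}(E)\ge\int_Ef\ge\int_Uf-\epsilon$. Sum over these neighborhoods and let $\epsilon\to0$. ∎

## 5. Proof of Theorem 1.2 via first-passage sets

For $k>h$, write $\bar\lambda_k=e^{-4\beta(k-h)}\lambda$ and $E_k=E_{\bar\lambda_k}$, and set $E_h=Q$. By Proposition 2.9, $Lp_k\to\sum_{j>k}\bar\lambda_j$ for each fixed $k-h\ge0$.

### 5.1. The lower bound

Let $k^*\ge h$ be maximal with $E_{k^*}\ne\emptyset$. For $h<k\le k^*$, shrink $E_k$ slightly to a convex set $E_k'$, so that each $E'_k$ lies in the interior of the preceding one. Interpret $LE_h'$ as $\Lambda_L$, and put
$$z_k=\inf_{D\supset LE_k'}\hat\pi_D^k(\varphi\ge0\text{ on }LE_k').$$

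For $k<k^*$, the event in $z_k$ contains the intersection of two increasing events. The first is that $\varphi\ge0$ on $L(E_k'\setminus E_{k+1}')$. The second is that a circuit in $\{\varphi\ge k+1\}\cap LE_k'$ surrounds $LE'_{k+1}$, and $\varphi\ge0$ on $LE'_{k+1}$. By FKG, (2.3) and Corollary 4.2, conditioning on the outermost circuit,
$$z_k\ge\exp\big(-L^2p_k|E_k'\setminus E'_{k+1}|-L\operatorname{Per}(E'_{k+1})-o(L)\big)\,z_{k+1}.$$
Similarly, $z_{k^*}\ge\exp(-L^2p_{k^*}|E'_{k^*}|-o(L))$. Multiply these bounds and let $E_k'\to E_k$. By Lemma 4.4,
$$\limsup_{L\to\infty}-\frac1L\log z_h\le\sum_{k>h}\big(\operatorname{Per}(E_k)+\bar\lambda_k|Q\setminus E_k|\big)=\sum_{k>h}\Phi(\bar\lambda_k).\tag{5.1}$$

### 5.2. The costs of different levels add up

Tile $\Lambda_L$ by *blocks* $\mathsf B$ of side $s$, ignoring two leftover strips of width less than $s$. Fix a small $\delta>0$. Let $\mathsf B'\supset\mathsf B''$ be the squares concentric with $\mathsf B$ of sides $(1-\delta)s$ and $(1-2\delta)s$. We identify a family of blocks with their union, rescaled by $L$.

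For $e=xy$, let $M_e=\max(\varphi_x,\varphi_y)+\chi_e$. Under $\hat\pi_D^h$, and for $k>h$, let $D_k$ be the set of vertices not joined to $D^c$ by edges with $M_e<k$. Set $D_h=D$. The complements of these sets are analogues of the first-passage sets of the Gaussian free field [ALS].

Let $e=xy$ with $x\notin D_k$ and $y\in D_k$. Then $\varphi_x<k$, and the constraint $M_e\ge k$ gives $e$ the weight $e^{-\beta(k-\varphi_x)}e^{-\beta|k-\varphi_y|}$. Given this constraint, $M_e$ equals $\max(k,\varphi_y)$ plus a fresh exponential variable. Hence:

$$\text{given }D_{h+1},\dots,D_k,\text{ the variables }\varphi|_{D_k}\text{ and }(M_e)_{e\in\mathcal E(D_k)}\text{ are distributed as under }\hat\pi^k_{D_k}.\tag{5.2}$$

The sets $D_k$ can be very irregular. The next lemma, which rules out pinning, holds in every domain.

**Lemma 5.1.** *Let $\epsilon>0$, and let $\delta$ be small and $L$ large. For every finite $D\subset\mathbb Z^2$ and every family $V$ of blocks,*
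$$\hat\pi_D^0(\mathsf B'\subset D_1\text{ for all }\mathsf B\in V)\le\exp\Big(-L\int_Vf+\epsilon L\Big).$$

*Proof.* Let $\mathsf O$ be the event that for every $\mathsf B\in V$, an $\omega^0$-open circuit in $\mathsf B'$ surrounds $\mathsf B''$.

Condition on $D_1$, assuming that it contains all these $\mathsf B'$. By (5.2) and Proposition 4.1, w.h.p. the inner half of each annulus $\mathsf B'\setminus\mathsf B''$ contains a $\frac12$-open circuit. By Corollary 2.8, w.h.p. all these circuits lie in $\{\varphi\ge1\}$. They are then also $0$-open. So the probability in the lemma is at most
$$2\hat\pi_D^0(\mathsf O)\le2\mu(\mathsf O),$$
where the last step is Lemma 2.2(c).

Under $\mu$ and given $\mathsf O$, choose one circuit in each block. They are all positive with probability at least $2^{-(L/s)^2}=e^{-o(L)}$. Each then lies in a finite component of $\{\varphi\ge1\}$, whose outer boundary is a dual circuit. So all the squares $\mathsf B''$ lie in $F$. Now apply Proposition 4.5 and the integrability of $f$. ∎

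For $k>h$, let $U_k$ be the family of blocks for which $\mathsf B\setminus\mathsf B'$ contains a circuit in $\{\varphi\ge k\}$ around $\mathsf B'$. Such blocks have $\mathsf B'\subset D_k$. By (5.2) and Lemma 5.1, for any families $V_k$,
$$\hat\pi_D^h(U_k=V_k\text{ for }h<k\le h+M)\le\exp\Big(-L\sum_{k=h+1}^{h+M}\int_{V_k}f+M\epsilon L\Big).\tag{5.3}$$

### 5.3. The cost of the floor in one block

**Lemma 5.2.** *If $p_k\asymp1/L$, then uniformly over $D\supset\mathsf B''$,*
$$\hat\pi_D^k(\varphi\ge0\text{ on }\mathsf B'')\le\exp\big(-(1-o(1))|\mathsf B''|p_k\big).$$

*Proof.* Shift the heights so that the boundary is at $0$ and the floor at $-k$. Divide $\mathsf B''$ into cells by grid lines of mesh $b=\lfloor L^{2/5}\rfloor$. Reveal the $\omega^0$-clusters of all vertices outside the open cells.

By (2.4), no revealed cluster enters a cell by more than $L^{3/10}$, except with probability $e^{-cL^{3/10}}$. This error is negligible, since $|\mathsf B''|p_k\asymp L^{1/5}$. The unrevealed parts $V$ of the cells carry independent fields with laws $\hat\pi_V^0$.

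Let $x$ be at distance at least $2L^{3/10}$ from the grid lines, and fix $j$. By (2.3), some vertex of $V$ lies below $-k$ with probability at most $b^2p_k=o(1)$. Lowering $\varphi_x$ by $k+1-j$ and using Lemma 2.5, we get
$$\hat\pi_V^0(x\text{ is the only vertex below }-k)\ge e^{-4\beta(k+1-j)}\big(\mu(\varphi_0\le-j)-o(1)\big).$$
Letting $j\to\infty$ slowly, Proposition 2.9 shows that this is at least $(1-o(1))p_k$. These events are disjoint. So the cells violate the floor independently, each with probability at least $(1-o(1))b^2p_k$. ∎

### 5.4. The upper bound and the conclusion

Fix $M$, and consider the levels $h<k\le h+M$. Call a block *good* if the concentric square $5\mathsf B$ lies in $\Lambda_L$ and, for each such $k$, the square $3\mathsf B$ contains no $(k-\frac12)$-dual path of diameter $b/10$ or more.

There are $O(L^{4/5})$ blocks, and $O(L^{2/5})$ of them are near the boundary. By Proposition 4.1 and Lemma 2.2(b),
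$$\hat\pi_D^h(\text{more than }L^{7/10}\text{ blocks are not good})\le e^{-c_ML^{11/10}}.\tag{5.4}$$

In a good block, every horizontal or vertical strip of width $b/5$ in $3\mathsf B$ has a lengthwise $(k-\frac12)$-open crossing. These crossings belong to one cluster. That cluster meets every $*$-path from $\mathsf B$ that travels a distance $b$, and it lies entirely in $\{\varphi\ge k\}$ or entirely in $\{\varphi<k\}$. Thus a good block satisfies the following.

- If $\mathsf B\in U_k$, the cluster meets a circuit in $\{\varphi\ge k\}$. So $\mathsf B$ has no $k$-low vertex.
- If $\mathsf B\notin U_k$, the cluster meets a $*$-crossing of $\mathsf B\setminus\mathsf B'$ in $\{\varphi<k\}$. So $\mathsf B$ has no $k$-high vertex, and $\mathsf B'\setminus\mathsf B''$ contains a circuit in $\{\varphi<k\}$.

Let $k_{\mathsf B}=h+\#\{h<k\le h+M:\mathsf B\in U_k\}$. Call $\mathsf B$ *capped* if $k_{\mathsf B}<h+M$ and $\mathsf B'\setminus\mathsf B''$ contains a circuit in $\{\varphi\le k_{\mathsf B}\}$ around $\mathsf B''$. Let $G$ be the event that all but $L^{7/10}$ of the blocks with $k_{\mathsf B}<h+M$ are capped. By the second item, $G^c$ obeys the bound (5.4).

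Reveal the heights outside the squares $\mathsf B'$. This determines all $U_k$ and $k_{\mathsf B}$. In each capped block, continue up to the outermost circuit in its definition, and reveal all other blocks entirely. This determines $G$. The unrevealed regions are independent, with boundary values at most $k_{\mathsf B}$.

By Lemma 5.2, on $G$ the conditional probability of the floor is at most
$$\exp\Big(-(1-o(1))\sum_{\mathsf B\text{ capped}}|\mathsf B''|p_{k_{\mathsf B}}\Big)\le\exp\Big(-L\sum_{k=h+1}^{h+M}\bar\lambda_k|Q\setminus U_k|+C\delta L\Big).$$
Combine this with (5.3) and Lemma 4.4. For any $\epsilon>0$, small $\delta$ and large $L$,
$$\hat\pi_D^h\big(\varphi\ge0\text{ on }\Lambda_L,\ G,\ U_k=V_k\ \forall k\big)\le\exp\bigg(-L\sum_{k=h+1}^{h+M}\Big[\Phi(\bar\lambda_k)+\int_{V_k\triangle E_k}|f-\bar\lambda_k|\Big]+\epsilon L\bigg).\tag{5.5}$$
There are only $e^{o(L)}$ choices of $(V_k)$, and $\sum_{k>h+M}\Phi(\bar\lambda_k)\to0$ as $M\to\infty$. Together with (5.1) and (5.4), this proves (a).

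For (b), since $\{f=\lambda'\}$ is null, there is $c_0>0$ with $\int_S|f-\lambda'|\ge c_0$ for all $S\subset Q$ of area at least $\eta/2$. Choose $M\ge j$ with $\sum_{i>h+M}\Phi(\bar\lambda_i)<c_0/4$, and take $\epsilon=c_0/4$. Divide (5.4) and (5.5) by the lower bound (5.1). With conditional probability at least $1-e^{-cL}$, we have $|U_k\triangle E_k|\le\eta/2$, and the blocks that are not good cover area $o(L^2)$. The two items above then give (b). ∎

## 6. Proof of Theorem 1.3

Now let $\beta\le\beta_{\rm R}$. We show that lifting the surface clear of the floor costs only a power of $\log L$.

*Step 1: an exponential moment.* For $D\subset\Lambda_n$, $n\ge2$ and any $x$, we claim that
$$\hat\pi_D^0\big[e^{\beta|\varphi_x|/2}\big]\le n^C.\tag{6.1}$$
We use the complex translation of McBryan and Spencer [MS]. By Lemma 2.2(c), we may take $D=\Lambda_n$. Let $(\iota_e)$ be the unit current flow from $x$ to $D^c$. Then $|\iota_e|\le1$, $\sum\iota_e^2\le C\log n$, and, with suitable orientations, $\varphi_x=\sum\iota_e\nabla_e\varphi$.

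Write the condition that $\nabla\varphi$ has zero circulation around each face as an integral over an angle $\theta$ at that face. For $|t|\le\beta/2$ this gives
$$\hat Z_D^0\,\hat\pi_D^0[e^{t\varphi_x}]=\int\prod_{e\in\mathcal E(D)}\psi(\nabla_{e^*}\theta-it\iota_e)\,d\theta,\qquad\psi(\theta)=\frac{\sinh\beta}{\cosh\beta-\cos\theta}.$$
For real $\theta$ and $|u|\le\beta/2$,
$$|\psi(\theta-iu)|\le\frac{\sinh\beta}{\cosh\beta-\cos\theta\cosh u}\le\psi(\theta)e^{Cu^2}.$$
This proves (6.1).

Let $J=\lceil C_1\log L\rceil$ with $C_1$ large. By (6.1),
$$\hat\pi_D^0(\max|\varphi|>J)\le1/L\qquad\text{for all }D\subset\Lambda_L.\tag{6.2}$$
Since $\pi^0_{\Lambda_L}$ is dominated by $\pi^J_{\Lambda_L}$, we get $\max\varphi\le2J$ w.h.p.

*Step 2: one long connection.* Let $n=\lfloor L/\log^2L\rfloor$. By (6.1), under $\hat\pi^0_{B_{n-1}}$,
$$\mathbb E[\varphi_x\varphi_y]=\mathbb E[|\varphi_x\varphi_y|;\,x\leftrightarrow y\text{ in }\omega^0]\le C\log^2n\cdot\mathbb P(x\leftrightarrow y\text{ in }\omega^0)^{1/2}.$$
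Apply Theorem 2.3(b) with $\ell=\lfloor n/8\rfloor$. The variance there is at least a constant, while pairs within distance $n/\log^3n$ contribute only $O(1/\log n)$ to it. So there are $x,y$ at a distance $d\in[n/\log^3n,\,n/4]$ with $\mathbb P(x\leftrightarrow y\text{ in }\omega^0)\ge1/n$.

Combine this event with its mirror image, using Lemma 2.2(a) and (c). For any $D\supset B_{4n}(z)$ and any unit coordinate vector $e$, the vertex $z$ is joined to $z+2de$ by an $\omega^0$-open path in $B_{4n}(z)$ with $\hat\pi_D^0$-probability at least $n^{-2}$.

*Step 3: lifting the surface.* Let $\Lambda^{(k)}$ be the set of vertices at distance more than $20kn$ from $\Lambda_L^c$. Let $k<J$ and $D\supset\Lambda^{(k)}$. Take a square whose side is a multiple of $2d$ and whose boundary lies at distance between $5n$ and $10n$ from $(\Lambda^{(k)})^c$.

Chain the connections of Step 2 around this square. There are $O(\log^5L)$ of them. They produce an open circuit around $\Lambda^{(k+1)}$, whose sign is positive with probability $\frac12$. So, with $\hat\pi_D^k$-probability at least $e^{-C\log^6L}$, a circuit in $\{\varphi\ge k+1\}\cap\Lambda^{(k)}$ surrounds $\Lambda^{(k+1)}$.

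Iterate this, conditioning on outermost circuits, and finish with (6.2). With $\Lambda'=\Lambda^{(J)}$, we obtain
$$\hat\pi^0_{\Lambda_L}(\varphi\ge0\text{ on }\Lambda')\ge e^{-\log^8L},\qquad|\Lambda_L\setminus\Lambda'|=O(L^2/\log L).\tag{6.3}$$

*Step 4: conclusion.* Apply Lemma 2.1(b) to $\Lambda'$, with $N=L^2/\log L$ and $j=\lfloor\frac1{2\beta}\log L-\frac3\beta\log\log L\rfloor$. Its right-hand side is at most $2e^{-c\log^{11}L}$, which is negligible compared with (6.3). So under $\pi^0_{\Lambda_L,\Lambda'}$, w.h.p. fewer than $N$ sites of $\Lambda'$ have height at most $j$. The same holds under $\pi^0_{\Lambda_L}$, which dominates this measure. ∎

## Appendix A. Proof of Lemma 4.4

The function $f$ is a variational curvature of the square in the sense of [BGT]. The computation below adapts the description of planar Cheeger sets in [KL].

Let $w=|\mathcal W|$ and $m=\tau(e_1)$. For a convex body $E\subset Q$, and $t$ less than its inradius with respect to $\mathcal W$, put
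$$E^t=\{x:x+t\mathcal W\subset E\},\qquad G_t=E^t+t\mathcal W.$$
The sets $G_t$ are continuous and decreasing in $t$, with $G_0=E$. The standard formulas for inner parallel bodies and mixed areas [Sch] read
$$\tfrac{d}{dt}|E^t|=-\operatorname{Per}(E^t),\qquad\operatorname{Per}(G_t)=\operatorname{Per}(E^t)+2wt,\qquad|G_t|=|E^t|+t\operatorname{Per}(E^t)+wt^2.$$
Hence $|G_t|-t\operatorname{Per}(G_t)=|E^t|-wt^2$. Differentiating gives $d|G_t|=t\,d\operatorname{Per}(G_t)$ as measures in $t$.

Let $t_E$ be the solution of $|E^t|=wt^2$, so that $\operatorname{Per}(G_{t_E})=|G_{t_E}|/t_E$. Let $f_E(x)=1/\sup\{t\le t_E:x\in G_t\}$. For $0\le u\le t_E$,
$$\operatorname{Per}(G_u)=\frac{|G_{t_E}|}{t_E}-\int_u^{t_E}\frac{d|G_t|}{t}=\int_{G_u}f_E.\tag{A.1}$$

For $E=Q$ we have $|Q^t|=(1-2mt)^2$. So $t_Q=1/\lambda_c$, $G_{1/\lambda}=E_\lambda$ for $\lambda\ge\lambda_c$, and $f_Q=f$. For convex $E\subset Q$ we have $t_E\le t_Q$, and $G_t$ is contained in the corresponding set for $Q$. So $f_E\ge f$ on $E$, and (A.1) with $u=0$ gives $\int_Ef\le\operatorname{Per}(E)$.

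Intersecting a convex set with $Q$ does not increase its perimeter. Neither does replacing a connected polygon by its convex hull. The inequality therefore holds for all polygonal sets, one component at a time. It extends to sets of finite perimeter by approximation and Fatou's lemma.

Finally, for $\lambda\ge\lambda_c$ the formulas above give
$$|E_\lambda|=1-\frac{4m^2-w}{\lambda^2},\qquad\operatorname{Per}(E_\lambda)=4m-\frac{2(4m^2-w)}{\lambda}.$$
This yields the first identity of the lemma, which is trivial for $\lambda<\lambda_c$. Continuity of $|E_\lambda|$ shows that $\{f=\lambda\}$ is null for $\lambda\ne\lambda_c$. The second identity follows from the first, because $\int_{E_\lambda}f=\operatorname{Per}(E_\lambda)$ by (A.1), $f\le\lambda$ on $E_\lambda$, and $f\ge\lambda$ on $Q\setminus E_\lambda$. ∎
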